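\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\ring}[1]{\mathbb{#1}}
\def\newterm#1{{\it #1}}
\def\claim#1{{\it #1}}
\def\va{{\mathbf a}}
\def\vn{{\mathbf n}}
\def\vu{{\mathbf u}}
\def\vv{{\mathbf v}}
\def\vw{{\mathbf w}}
\def\vx{{\mathbf x}}
\def\vy{{\mathbf y}}
\def\EE{{\mathbb E}}

\begin{document}

\title{Freezing of Hard-Sphere Mixtures into Hexagonal Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\section{The Freezing Problem}

In 1957, computer experiments indicated that crowded balls form a
crystal even when they obey no law except that they may not
overlap~\cite{AW,WJ}. A proof for equal balls in $\ring{R}^3$ is still
lacking~\cite{BMP}. For balls of two sizes, Lebowitz and Rowlinson
deduced from an approximate theory that the species always
mix~\cite{LR}. Biben and Hansen predicted instead that very unequal
balls separate~\cite{BH}, and simulations indicate that the large
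balls separate by freezing~\cite{DRE}. This article proves that they
do so in the limit of small size ratio, and it locates the freezing
curve. It then constructs a mixture with countably many sizes that has
a first-order transition from a dilute gas to a perfect crystal.

The large balls have radius one. A \newterm{packing} is a set
$V\subset\ring{R}^3$ of centers of nonoverlapping unit balls. The
\newterm{gap} of two balls is the distance between their surfaces. A
packing is \newterm{layered} if it is a close-packed stack of
hexagonal layers extending through all of space, as the FCC and HCP
packings are. A layered packing has
\[
\rho=1/\sqrt{32}
\]
centers per unit volume. Fejes T\'oth conjectured, and Hales proved,
that a nonempty packing is layered if every ball touches twelve
others~\cite{Hales12}. We show that entropy alone can bring this
hypothesis about.

Laws of random packings carry the usual weak topology, which is
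compact. The \newterm{intensity} of a translation-invariant law is the
mean number of centers per unit volume.

Consider unit balls of activity $\tilde z$ together with balls of
radius $r$ and activity $\zeta$. In a \newterm{Gibbs measure}, the
balls centered in any bounded region, given all the others, form a
Poisson process with these activities, conditioned on having no
overlaps. The \newterm{pressure} is the limit, over large cubes, of
the logarithm of the partition function per unit volume. We describe
the mixture by two parameters. The first is the nominal volume
fraction $\eta=\frac43\pi r^3\zeta$ of the small balls. The second is
the \newterm{effective activity} $z=\tilde z\,\Xi(1)$, where $\Xi(q)$
is the probability that the gas of small balls alone leaves room for a
ball of radius $q$ at the origin. Let $\Pi_r(z,\eta)$ be the pressure
of the mixture minus that of the small balls alone. Let $p(z)$ be the
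pressure of unit balls alone at activity $z$.

\begin{theorem}[freezing curve]\label{thm:two}
There is a constant $\sigma\in\ring{R}$ with the following property.
Fix $z>0$ and $\tau\in\ring{R}$, and let $r\to0$ with
\begin{equation}\label{eqn:eta}
\eta=\frac r3\left(\log\frac1r+\log\log\frac1r+\tau\right).
\end{equation}
Then
\[
\Pi_r(z,\eta)\longrightarrow\max\{\,p(z),\ \rho\,(\log z+3\tau+\sigma)\,\}.
\]
Let $\nu$ be any limit of the laws of the unit balls under
translation-invariant Gibbs measures of these mixtures.
\begin{enumerate}
\item If the first term of the maximum is strictly larger, then $\nu$
  is a Gibbs measure for unit balls alone at activity $z$.
\item If the second term is strictly larger, then $\nu$-almost every
  packing is layered.
\end{enumerate}
\end{theorem}

Thus a vanishing volume fraction of small balls takes the unit balls,
at any activity, directly to close packing. Far beyond the curve, the
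species separate completely.

\begin{theorem}[demixing]\label{thm:demix}
There is $\eta_0>0$ with the following property. Fix $0<\iota<\rho$.
Let $r\to0$, with $\eta\le\eta_0$ and $\eta/(r\log\frac1r)\to\infty$;
for example, $\eta$ may be constant. Take translation-invariant Gibbs
measures, at any activities $\tilde z$, in which the unit balls have
intensity $\iota$. Under every limit law, the packing of unit balls is
layered with probability $\iota/\rho$ and empty otherwise.
\end{theorem}

For the third theorem, take radii $r_1>r_2>\cdots$ and activities
$\zeta_1,\zeta_2,\ldots$. Start with unit balls of activity $z$
centered in a cube $\Lambda$, always of side at least one. Add the
species one at a time. Species $k$ enters with activity $\zeta_k$ and
has its centers in the slightly larger cube
\[
\Lambda_k=\Lambda+[-3+2^{-k},\,3-2^{-k}]^3.
\]
When it enters, the activity of each earlier species, of radius $q$
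say, is divided by the probability $\Xi(q)$ for the gas of species $k$
alone. This keeps the earlier effective activities fixed. Let
$\mu^K_{\Lambda,z}$ be the law of the unit balls in the hard-sphere
mixture obtained after $K$ steps.

\begin{theorem}[first-order freezing]\label{thm:many}
For every $\varepsilon>0$ there are radii $r_k$, activities $\zeta_k$
with $\sum_k\frac43\pi r_k^3\zeta_k<\varepsilon$, and $z_c>0$ with the
following properties. For all $\Lambda$ and $z$, the laws
$\mu^K_{\Lambda,z}$ converge in total variation to a law
$\mu_{\Lambda,z}$, under which almost surely no two unit balls touch.
Let $\nu$ be any limit, as $\Lambda$ grows, of $\mu_{\Lambda,z}$ seen
from a uniformly random point of $\Lambda$.
\begin{enumerate}
\item If $z<z_c$, then $\nu$ has intensity at most $\varepsilon$.
\item If $z>z_c$, then $\nu$-almost every packing is layered.
\end{enumerate}
\end{theorem}

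A layered packing has a two-dimensional lattice of periods, so the
dense phase has long-range order of both position and orientation.

These results stop short of a phase transition for equal balls, or for
two sizes at a fixed ratio. In Theorems~\ref{thm:two}
and~\ref{thm:demix}, the limit $r\to0$ follows the infinite-volume
limit. In Theorem~\ref{thm:many}, the model is fixed and the
infinite-volume limit comes last. The price is that there are
infinitely many sizes and that the crystal has no thermal vibrations.
We do not determine which stackings occur.

\section{Definitions and Review}

The next two lemmas are quoted from the literature.

\begin{lemma}[Hales]\label{lemma:hales}
A nonempty packing in which every ball touches twelve others is
layered~\cite{Hales12}; see also~\cite{BS}. A packing has at most
$(\rho+o(1))|\Lambda|$ centers in a large cube
$\Lambda$~\cite{Kepler}.
\end{lemma}

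A \newterm{code} is a set of unit vectors in $\ring{R}^3$ with
pairwise angles at least $\pi/3$.

\begin{lemma}[codes]\label{lemma:code}
A code has at most twelve points~\cite{SW}. At most nine lie in a
closed hemisphere~\cite{GFT}. If nine do, then six of them form a
regular hexagon on its boundary~\cite{Kertesz}.
\end{lemma}

By compactness, for small $b>0$ no ball of a packing has gap at most
$b$ with thirteen others. Let $m_b(V)$ be the number of pairs in $V$
with gap at most $b$. For a translation-invariant law, let $\iota_b$
be the mean number of such pairs per unit volume. Under weak
convergence, the intensity is continuous and $\iota_b$ is upper
semicontinuous.

\begin{lemma}\label{lemma:recognize}
Suppose that a translation-invariant law has intensity $\iota$ and
that $\iota_b\ge6\iota$ for arbitrarily small $b>0$. Then the packing
is layered with probability $\iota/\rho$ and empty otherwise.
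\end{lemma}

\begin{proof}
Almost surely every ball has exactly twelve others within each of a
sequence of gaps $b\to0$, and so it touches them. Apply
Lemma~\ref{lemma:hales} and compare intensities.
\qed\end{proof}

We write $\int dV$ for $\sum_{n\ge0}\frac1{n!}\int d\vv_1\cdots
d\vv_n$, taken over packings in $\Lambda$. For integrals over all
finite sets, summing over the splittings $V=V_1\sqcup V_2$ and
integrating over $V$ is the same as integrating over $V_1$ and $V_2$
separately. We use this rule without comment.

\begin{definition}[solvent,~$Z_S$]
A \newterm{solvent} $S$ is a finite, possibly empty, list of radii
$r_j\le2^{-j-7}$ with activities. Let $Z_S(A\,|\,V)\ge1$ be the
partition function of solvent balls centered in $A$ that overlap
neither one another nor the unit balls of $V$. Write
$Z_S(\Lambda^+|\,V)$ when species $j$ is centered in $\Lambda_j$.
\end{definition}

The function $Z_S$ is increasing and submultiplicative in $A$ and
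decreasing in $V$. Adding volume $v$ to the region available to each
species multiplies it by at most $e^{Cv}$, where $C$ is the total
activity. In particular, $\log Z_S$ is uniformly Lipschitz in the
position of each unit ball.

\begin{definition}[$\beta$,~$\delta$,~$L$,~$f_r$]
Set $\beta=3\eta/(2r)$. When $\eta$ is given by \eqref{eqn:eta}, set
\[
\delta=r/\beta,\qquad L=\log(1/\delta),\qquad
f_r(h)=\exp\bigl(\beta\,(1-h/2r)_+^2\bigr).
\]
Write $f_r(V)$ for the product of $f_r(h)$ over the gaps $h$ of all
pairs in $V$.
\end{definition}

As $r\to0$, we have $2\beta-L\to\tau+\log2$. For $0\le g\le2\beta$,
\begin{equation}\label{eqn:f}
f_r(\delta g)=\chi\,\delta^{-1/2}w_r(g),\qquad
w_r(g)=e^{-g+g^2/4\beta}\le e^{-g/2},
\end{equation}
where $\chi=e^{\beta-L/2}$ and $\chi^6\to8e^{3\tau}$. Set $w_r=0$
outside $[0,2\beta]$. We also have $f_r(\delta g)\ge e^{\beta-g}$ for
all $g\ge0$.

\begin{definition}[weights]
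Fix a solvent $S$ and numbers $z>0$, $\tau\in\ring{R}$, $s\ge0$, and
$0<b\le1/10$. For a packing $V\subset\Lambda$, set
\[
W_0(V)=z^{|V|}\,Z_S(\Lambda^+|\,V)\,e^{-s\,m_b(V)},\qquad
W_r(V)=W_0(V)f_r(V).
\]
Their pressures are denoted $p_0$ and $p_r$.
\end{definition}

The solvent and the parameter $s$ are needed only for
Theorem~\ref{thm:many}. Cubes at distance $10$ do not interact, so
partition functions are supermultiplicative over such cubes. Hence the
pressures exist, and for every cube
\begin{equation}\label{eqn:super}
\log\int W_r\,dV\le(|\Lambda|^{1/3}+10)^3\,p_r.
\end{equation}
The same holds for $W_0$, and for $W_0$ times any finite product of
factors $f_r$.

Positive constants $c,C$ may depend on the fixed data. They do not
depend on $r$, $\Lambda$, $V$, or the block size $R$ used below,
unless a subscript says so.

\section{Strategies}

When two unit balls nearly touch, they leave more room for the small
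balls. Integrating out the small balls therefore produces the factor
$f_r$. By \eqref{eqn:f}, each near contact gains a factor
$\delta^{-1/2}$, while each independent constraint on the positions
costs a factor $\delta$. A layered packing has six contacts and three
coordinates per ball, and so it breaks even.

The main estimate says that each ball with between one and eleven near
contacts loses a power of $\delta$. It must hold for every contact
pattern, however redundant its constraints. We prove it by sweeping a
plane through the packing in a random direction and locating each ball
from its earlier neighbors. Hales's theorem then splits space into
layered blocks, blocks without near contacts, and a small remainder.
The two kinds of block give the two terms in Theorem~\ref{thm:two}.
For Theorem~\ref{thm:many} we repeat the argument with ever smaller
balls, each new species sharpening the corner left by the last.

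\begin{remark}[sticky spheres]
Stell observed that redundant contacts make Baxter's model of adhesive
spheres unstable~\cite{Stell}. Cell theory balances contacts against
coordinates in an assumed crystal, and it predicts coexistence with
close packing for very short attractions~\cite{BHF,CF}. Vega proposed
such a picture for mixtures with infinite size ratio~\cite{Vega}. The
heuristic above belongs to these works. Our task is to exclude every
other arrangement.
\end{remark}

\begin{remark}[depletion]
The attraction $f_r$ is due to Asakura and Oosawa~\cite{AO}. Jansen
and Tsagkarogiannis integrate out small hard balls by a cluster
expansion, and use an effective activity, to study the gas
phase~\cite{JT}. Section~\ref{sec:depletion} follows that approach.
For a fixed finite number of balls in an ideal bath whose activity
tends to infinity, concentration on clusters with the most contacts is
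proved in~\cite{FKRZ}.
\end{remark}

\begin{remark}[transitions in the continuum]
Phase transitions are known for the Widom--Rowlinson mixture, in which
like particles overlap freely~\cite{Ruelle71}, for certain long-range
attractions with many-body repulsion~\cite{LMP}, and for a radial
potential with a slowly decaying tail~\cite{OpenAI}. These results do
not assert that a crystal forms. Bowen, Michelen, and Perkins prove a
transition for hard disks in the hyperbolic plane, using
nonamenability~\cite{BMP}. At zero temperature, Flatley and Theil
prove FCC crystallization for potentials with a three-body
term~\cite{FT}. The order of limits in Theorem~\ref{thm:two} is that
of Lebowitz and Penrose~\cite{LP}, with the range of attraction
tending to zero rather than infinity.
\end{remark}

\section{Main Estimate}

\begin{definition}[bond,~$G$,~$I$]
A \newterm{bond} is a pair of balls with gap $h\le2r$. Its
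\newterm{scaled gap} is $g=h/\delta$. A unit ball is \newterm{free} if
it has no bond to another unit ball, \newterm{full} if it has twelve,
and \newterm{irregular} otherwise. For a finite packing, let $m$ be
the number of bonds, $G$ the sum of their scaled gaps, and $I$ the
number of irregular balls.
\end{definition}

For a code $U$ and a unit vector $\vn$, let $\operatorname{rk}(\vn)$
be the dimension of the span of $\{\vu\in U:\vu\cdot\vn<0\}$. In this
section $\EE$ is the uniform average over $\vn$.

\begin{lemma}[hemispheres]\label{lemma:hemi}
Let $U$ be a code with $d$ points. If $1\le d\le11$, then
$\EE\operatorname{rk}>d/4$. If $d=12$, then $\operatorname{rk}(\vn)=3$
for every $\vn$.
\end{lemma}

\begin{proof}
Let $k$ be the number of points with $\vu\cdot\vn<0$. By
Lemma~\ref{lemma:code}, $k\le8$. An open half of a great circle holds
at most three points of a code. Hence
$\operatorname{rk}(\vn)\ge\psi(k)$, where $\psi$ takes the values
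$0,1,2,2$ at $0,1,2,3$ and the value $3$ afterwards.

Let $d=12$. Then $k\ge3$. If $k=3$, the equator carries a regular
hexagon of $U$. This confines the three points to the cap of radius
$\arcsin(1/\sqrt3)<\pi/3$ about $-\vn$. Three points of a code on a
half great circle span an arc of at least $2\pi/3$, so these three are
independent.

Let $d\le11$. Set $j=k-d/2$ and $\Delta=\psi(k)+\psi(d-k)-d/2$.
Pairing $\vn$ with $-\vn$, we see that it is enough to prove
$\EE\Delta>0$. If $d\le5$, then $\Delta\ge1/2$. In the other cases the
possible values, in order of increasing $|j|$, are as follows.
\[
\begin{array}{r|l@{\qquad}r|l}
d\ &\ \Delta&d\ &\ \Delta\\ \hline
6\ &\ 1,\ 2,\ 1,\ 0&9\ &\ 3/2,\ 1/2,\ 1/2,\ -1/2\\
7\ &\ 3/2,\ 3/2,\ 1/2,\ -1/2&10\ &\ 1,\ 1,\ 0,\ 0\\
8\ &\ 2,\ 1,\ 1,\ 0,\ -1&11\ &\ 1/2,\ 1/2,\ -1/2
\end{array}
\]
Thus $\Delta\ge(4-j^2)/4$ for $6\le d\le10$, and
$\Delta\ge(13/4-j^2)/6$ for $d=11$.

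\claim{We claim that $\EE j^2<4$ for $d\le10$ and that $\EE j^2<13/4$
for $d=11$.} The signs of $\vu\cdot\vn$ and $\vu'\cdot\vn$ have
correlation $\frac2\pi\arcsin(\vu\cdot\vu')$. Also $\arcsin x\le
x+0.024$ for $x\le1/2$. Therefore
\[
2\pi\,\EE j^2=\sum_{\vu,\vu'\in U}\arcsin(\vu\cdot\vu')
\le\Bigl|\sum_{\vu\in U}\vu\Bigr|^2+0.571\,d+0.024\,d(d-1).
\]
The caps of radius $\pi/6$ about the points of $U$ do not overlap.
Their union has area $2\pi(1-y)$, where $y=1-d(1-\sqrt3/2)$, and the
position vector integrates over it to $\frac\pi4\sum\vu$. Among sets
of that area, a cap gives the longest integral, of length
$\pi(1-y^2)$. So $|\sum\vu|\le4(1-y^2)$. For $d\le10$ we obtain
\[
2\pi\,\EE j^2\le16+5.71+2.16<8\pi.
\]
For $d=11$ we obtain $2\pi\,\EE j^2\le9.63+6.29+2.64<13\pi/2$.
\qed\end{proof}

Call $\vw$ \newterm{lower} than $\vv$ if $\vw\cdot\vn<\vv\cdot\vn$.
Given $c>0$, let $k(\vv,\vn)\in\{0,1,2,3\}$ be the largest number of
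lower balls bonded to $\vv$ whose unit directions from $\vv$ have Gram
determinant greater than $c$.

\begin{lemma}[sweep]\label{lemma:sweep}
There is $c>0$ such that, for small $r$, every finite packing $V$ has
a direction $\vn$ with
\[
\sum_{\vv\in V}k(\vv,\vn)\ge m/2+cI.
\]
\end{lemma}

\begin{proof}
By averaging, it suffices to show that $k(\vv,\vn)$ is identically $3$
at a full ball, and that $\EE k(\vv,\vn)\ge d/4+c$ at an irregular
ball with $d$ bonds. Otherwise there are counterexamples $\vv_i$ with
$c_i\to0$ and $r_i\to0$. We may assume that their bond directions
converge to a code with $d$ points. If $\vn_i\to\vn$, then $\liminf
k(\vv_i,\vn_i)\ge\operatorname{rk}(\vn)$. This contradicts
Lemma~\ref{lemma:hemi}, by compactness of the sphere if $d=12$ and by
Fatou's lemma if $d<12$.
\qed\end{proof}

\begin{definition}[ancestry,~$\Psi$]
A \newterm{kernel} is a measurable function $\kappa(\vy;\vx)\ge0$ of a
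tuple $\vy$ of one, two, or three points and a point $\vx$, which
vanishes unless $\vy$ has diameter at most $5$. Its \newterm{mass} is
$\sup_\vy\int\kappa(\vy;\vx)\,d\vx$. An \newterm{ancestry} on a finite
packing assigns to each ball a tuple of at most three other balls, its
\newterm{parents}, with no directed cycles. Its weight is the product
of $\kappa(\vy;\vx)$ over the balls $\vx$ with a nonempty tuple $\vy$
of parents. Let $\Psi(V)$ be the total weight of the ancestries on
$V$.
\end{definition}

\begin{lemma}[counting]\label{lemma:count}
There is an absolute constant $C_0\ge e$ such that, for a kernel of
mass at most $M$,
\[
\int(C_0M)^{-|V|}\,\Psi(V)\,dV\le e^{|\Lambda|/M}.
\]
\end{lemma}

\begin{proof}
A point of a packing lies in at most $C_1$ tuples of at most three
points and of diameter at most $5$. Set $C_0=eC_1$ and
$\theta=1/(C_0M)$.

Let $P\sqcup A$ be a finite packing. Consider its extensions by a set
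$X$ with $|A|+|X|\le n$, in which each ball of $X$ is given parents,
with no cycles and with at least one parent outside $P$. Let
$T_n(P,A)$ be the integral over $X$ of $\theta^{|X|}$ times the total
weight of these assignments.

\claim{We claim that $T_n(P,A)\le e^{|A|}$.} This is clear for $n=0$.
If $A$ is empty, then so is $X$, because there are no cycles.
Otherwise pick $\vv\in A$. Let $X'$ consist of the balls of $X$ whose
parents all lie in $P\cup\{\vv\}$. Each has one of at most $C_1$
tuples of parents. Move $\vv$ to $P$, and move $X'$ to $A$. What
remains is an extension counted by $T_{n-1}$. Induction and
integration over $X'$ give
\[
T_n(P,A)\le e^{|A|-1}\sum_{l\ge0}\frac{(e\theta C_1M)^l}{l!}=e^{|A|}.
\]

Finally take $P$ empty, let $A$ be the set of balls without parents,
and let $n\to\infty$. The integral in the lemma is at most
$\int(e\theta)^{|A|}dA\le e^{e\theta|\Lambda|}$.
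\qed\end{proof}

\begin{definition}[$\kappa_1$]
For $\vy=(\vy_1,\ldots,\vy_k)$, set
\[
\kappa_1(\vy;\vx)=\delta^{-k}e^{-(g_1+\cdots+g_k)/4}
\]
if $\vx$ is bonded to each $\vy_i$, with scaled gap $g_i\ge0$, and the
directions have Gram determinant greater than the constant $c$ of
Lemma~\ref{lemma:sweep}. Otherwise set $\kappa_1=0$.
\end{definition}

On the support of $\kappa_1$, the map $\vx\mapsto(g_1,\ldots,g_k)$ has
Jacobian at least $\delta^{-k}\sqrt c$. Its fibers lie in spheres or
circles of radius at most $3$, or in pairs of points. By the coarea
formula, the mass of $\kappa_1$ is bounded independently of $r$.

\begin{theorem}[main estimate]\label{thm:main}
For small $r$ and every cube $\Lambda$,
\[
\int e^{cLI+G/4}\,f_r(V)\,dV\le e^{C|\Lambda|}.
\]
\end{theorem}

\begin{proof}
Given $V$, take $\vn$ from Lemma~\ref{lemma:sweep}. Give each ball
$\vv$ the $k(\vv,\vn)$ lower neighbors in the definition of that
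number as its parents. This is an ancestry, and it uses each bond at
most once. With the kernel $\kappa_1$, equation \eqref{eqn:f} gives
\[
e^{cLI+G/4}f_r(V)\le\chi^m\,\delta^{-m/2-cI}\,e^{-G/4}\le\chi^m\,\Psi(V).
\]
Since $m\le6|V|\le C|\Lambda|$, Lemma~\ref{lemma:count} applies.
\qed\end{proof}

\section{Rigid Patches}

The centers of a layered packing $H$ are the vertices of a
face-to-face tiling by regular tetrahedra and octahedra of edge $2$.
We call the tiles \newterm{cells}. Each has diameter less than $3$.
From now on $R$ is a large real number.

\begin{definition}[patch,~$\ell_e$]
For an open cube $Q$ of side $R$, the \newterm{patch} $B=B(H,Q)$ is
the set of vertices of the cells that meet $Q$. Its \newterm{edges}
are its touching pairs. For $u:B\to\ring{R}^3$ and an edge
$e=\{\va,\va'\}$, set
\[
\|u\|=\max_{\va\in B}|u_\va|,\qquad
\ell_e(u)=\tfrac12(\va-\va')\cdot(u_\va-u_{\va'}).
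\]
\end{definition}

A patch has $\rho R^3+O(R^2)$ points and $6|B|-O(R^2)$ edges. If each
point $\va$ is moved to $\va+\delta u_\va$, the scaled gap $g_e$ of an
edge satisfies
\begin{equation}\label{eqn:linear}
\ell_e(u)\le g_e\le\ell_e(u)+\delta\|u\|^2.
\end{equation}

\begin{definition}[standard,~$T_\vy$]
The \newterm{standard triangle} has vertices $\va_1=(0,0,0)$,
$\va_2=(2,0,0)$, and $\va_3=(1,\sqrt3,0)$. A layered packing is
\newterm{standard} if it contains this triangle. For a triple $\vy$ of
mutually bonded balls, let $T_\vy$ be the orientation-preserving
isometry whose inverse takes $\vy_1$ to the origin, $\vy_2$ to the
positive first axis, and $\vy_3$ to the half-plane $x_2>0$, $x_3=0$.
\end{definition}

\begin{lemma}[rigidity]\label{lemma:rigid}
For every $u$ on a patch there is an infinitesimal rigid motion $\xi$
with
\[
\|u-\xi\|\le CR^2\max_e|\ell_e(u)|.
\]
Suppose that the standard triangle is a face of a cell meeting $Q$,
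that $u_{\va_1}=0$, that $u_{\va_2}$ is on the first axis, and that
$u_{\va_3}$ is in the plane $x_3=0$. Then we may take $\xi=0$.
\end{lemma}

\begin{proof}
Let $\ell^*$ be the maximum. The edge frameworks of the regular
tetrahedron and octahedron are infinitesimally rigid. So on each cell
meeting $Q$, the function $u$ is within $C\ell^*$ of an infinitesimal
motion. The motions of two cells with a common face differ by at most
$C\ell^*$ on that face, hence by at most $CR\ell^*$ on $B$. A generic
segment in $Q$ joins any two of these cells through a chain of $O(R)$
common faces. This proves the first assertion. The only infinitesimal
motion that satisfies the six linear conditions in the second
assertion is zero. Under them, we may use the zero motion on the first
cell of the chain.
\qed\end{proof}

\begin{lemma}\label{lemma:few}
Let $A_R$ be the set of points within distance $10R$ of the origin
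that lie in some standard layered packing. Then $|A_R|\le CR^3$. At
most $e^{CR^2}$ subsets of $A_R$ are patches $B(H,Q)$ with $H$
standard and $Q$ of side $R$.
\end{lemma}

\begin{proof}
A layered packing lies in a congruent copy of one fixed lattice, which
contains all three possible positions of each layer. Only finitely
many copies contain the standard triangle. This bounds $|A_R|$. In
each copy there are $e^{O(R)}$ choices for the relevant layers. There
are $R^{O(1)}$ choices for $Q$ up to an error of $1$. After these
choices, only $O(R^2)$ points are in doubt.
\qed\end{proof}

\begin{lemma}[local layers]\label{lemma:local}
For every $R$ there is $D$ such that the following holds for small
$r$. Let $\vv$ be a full ball of a packing $V$, with no irregular ball
within distance $D$. Then there are a layered packing $H$ and an
injection $\va\mapsto\vx_\va$, from the points of $H$ within $10R$ of
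$\vv$ to the full balls of $V$, such that
\begin{enumerate}
\item $|\vx_\va-\va|\le R^{-10}$,
\item $\vx_\va$ and $\vx_{\va'}$ are bonded exactly when $|\va-\va'|=2$,
\item the image contains every point of $V$ within $9R$ of $\vv$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\vv$ at the origin, $D\to\infty$,
and $r\to0$. Along a subsequence they converge to a packing, each
point of which is approached by balls that are eventually full or
eventually free. Let $H$ consist of the points of the first kind. A
ball bonded to a full ball is not free, so every ball of $H$ touches
twelve others of $H$. By Lemma~\ref{lemma:hales}, $H$ is layered. It
leaves no room for another unit ball, so it is the whole limit. The
three properties therefore hold far along the subsequence.
\qed\end{proof}

\begin{definition}[$J$,~$\sigma_S$]
For a patch $B$, set
\[
J(B)=\int_{\{u\,:\,\ell_e(u)\ge0\text{ for all }e\}}
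(1+\|u\|)^{-7}\,e^{-\sum_e\ell_e(u)}\,du.
\]
With the supremum running over layered $H$ and cubes $Q$ of side $R$,
set
\[
\sigma(R)=\sup\frac{\log\bigl(J(B)\,Z_S(Q\,|\,B)\bigr)}{\rho R^3},
\qquad
\sigma_S=\log8+\liminf_{R\to\infty}\sigma(R).
\]
\end{definition}

The infinitesimal motions form a space of dimension six, so $J(B)$ is
finite by Lemma~\ref{lemma:rigid}. Fix $\va_0\in B$. The functions
with $|u_\va-(\va-\va_0)|\le1$ for all $\va$ have $0\le\ell_e\le4$.
They show that $\sigma(R)$ is bounded below.

\section{Limiting Pressure}

\begin{theorem}\label{thm:limit}
The constant $\sigma_S$ is finite. Set $\lambda=\log
z+3\tau-6s+\sigma_S$. Then
\[
\lim_{r\to0}p_r=\max\{p_0,\rho\lambda\}.
\]
Moreover, let $N(V)$ be the number of balls that are not free. For
every fixed $t\in\ring{R}$,
\begin{equation}\label{eqn:upper}
\limsup_{r\to0}\ \limsup_{|\Lambda|\to\infty}\
\frac1{|\Lambda|}\log\int e^{tN}W_r\,dV\le\max\{p_0,\rho(\lambda+t)\}.
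\end{equation}
\end{theorem}

The theorem is the combination of the next two lemmas. Set
$\lambda(R)=\log z+3\tau-6s+\log8+\sigma(R)$.

\begin{lemma}[lower bound]
The function $\sigma(R)$ is bounded for large $R$, and $\liminf
p_r\ge\max\{p_0,\rho\lambda\}$.
\end{lemma}

\begin{proof}
Since $f_r\ge1$, we have $p_r\ge p_0$. Now take $R=L^2$, and take a
patch $B=B(H,Q)$ that attains $\sigma(R)$ to within $o(1)$. Write
$u=\xi+v$, where $\xi$ is an infinitesimal motion and $v$ is
orthogonal to all such motions in $(\ring{R}^3)^B$. Let $J^\perp$ be
the integral of $e^{-\sum\ell_e(v)}$ over the cone of those $v$ with
every $\ell_e(v)\ge0$. Since $\|u\|\ge|\xi|/\sqrt{|B|}$, we have
$J(B)\le C|B|^3J^\perp$.

By homogeneity, $\sum\ell_e(v)$ has mean $3|B|-6$ under the normalized
integrand. At least half of $J^\perp$ therefore comes from
$\sum\ell_e(v)\le6|B|$. For these $v$, Lemma~\ref{lemma:rigid} gives
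$|v|\le R^7$. Use these $v$, together with $|\xi|\le1$, to form
$V=\{\va+\delta u_\va:\va\in B\}$.

Every power of $R$ is $o(1/\delta)$. So \eqref{eqn:linear} shows that
$V$ is a packing in a cube of side $R+8$, and that
$\sum g_e=\sum\ell_e+o(1)$. Moreover, $\log Z_S(Q\,|\,V)=\log
Z_S(Q\,|\,B)+o(1)$ and $m_b(V)\le6|B|$. Each edge contributes at least
$e^{\beta-g_e}$, and $dV=\delta^{3|B|}du$. Hence
\[
\log\int W_r\,dV\ge|B|(\log z-6s+6\beta-3L)-C\beta R^2
+\rho R^3\sigma(R)-o(R^3).
\]
Here $\beta=o(R)$ and $6\beta-3L\to3\tau+\log8$. By \eqref{eqn:super},
\[
p_r\ge\Bigl(\frac R{R+18}\Bigr)^3\rho\,\bigl(\lambda(R)-o(1)\bigr).
\]
The main estimate bounds $p_r$ above, and $R=L^2$ takes all large
values. Both assertions follow.
\qed\end{proof}

\begin{lemma}[upper bound]
Inequality \eqref{eqn:upper} holds.
\end{lemma}

\begin{proof}
Fix a large $R$, and let $r$ be small in terms of $R$. By enlarging
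$\Lambda$, we may assume that it is tiled by \newterm{blocks} $Q^+$ of
side $R+100$. Each has a concentric open \newterm{core} $Q$ of side
$R$. Since $e^{tN}W_0\le e^{C|\Lambda|}$, the main estimate shows that
the packings that violate
\begin{equation}\label{eqn:typical}
I\le C|\Lambda|/L,\qquad G\le C|\Lambda|
\end{equation}
contribute at most $1$ to the integral, for a suitable $C$. Fix $V$
satisfying \eqref{eqn:typical}, and take its direction $\vn$ from
Lemma~\ref{lemma:sweep}.

Call a block \newterm{spoiled} if an irregular ball lies within the
distance $D$ of Lemma~\ref{lemma:local} from it. Any other block is
\newterm{solid} if it contains a full ball, and \newterm{fluid} if
not. The balls of a fluid block are free. In a solid block,
Lemma~\ref{lemma:local} provides $H$ and the balls $\vx_\va$. Those
with $\va\in B=B(H,Q)$ are called \newterm{inner}. Let $Y$ be the set
of balls that are neither inner nor in a fluid block. A solid block
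contributes $O(R^2)$ balls to $Y$, and the spoiled blocks contribute
$O_R(I)$ in all. Thus
\begin{equation}\label{eqn:Y}
|Y|\le C|\Lambda|/R.
\end{equation}

\claim{We claim that in each solid block, three low balls of $Y$
locate all the balls of the block.} Start at a lowest vertex of $Q$
and move a distance $20$ in the direction $-\vn$. Take a face of a
cell of $H$ containing the resulting point. Its vertices correspond to
a bonded triple $\vy$ of balls of $Y\cap Q^+$. These three balls are
lower than every ball within distance $6$ of $Q$.

Move $H$, $Q$, and $Q^+$ by the orientation-preserving isometry that
makes this face the standard triangle, keeping the labels $\vx_\va$.
On the larger patch $B^+=B(H,Q^+)$, define $u$ by
\begin{equation}\label{eqn:chart}
\vx_\va=T_\vy(\va+\delta u_\va).
\end{equation}
Then $u$ satisfies the six conditions of Lemma~\ref{lemma:rigid}, and
$\delta\|u\|\le CR^{-9}$. That lemma and \eqref{eqn:linear} give
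$\|u\|\le CR^2(\max g_e+\delta\|u\|^2)$. The last term can be absorbed
on the left. Hence
\begin{equation}\label{eqn:u}
\|u\|\le CR^2\max g_e\le L^2,
\end{equation}
which is the precise form of the claim. A bond belongs to the patches
$B^+$ of a bounded number of blocks. So the sum of $\|u\|$ over the
solid blocks is at most $CR^2|\Lambda|$. There are at most
$|\Lambda|/R^3$ blocks, and concavity gives
\begin{equation}\label{eqn:loss}
\sum_{\text{solid}}R^2\log(1+\|u\|)\le C|\Lambda|\frac{\log R}R.
\end{equation}

Next we put an ancestry on $Y$. For a bonded triple $\vy$, define
\[
\kappa_2(\vy;\vx)=\sum_{\va\in A_R}\delta^{-3}
\bigl(1+|\vx-T_\vy\va|/\delta\bigr)^{-4},
\]
and let $\kappa_2$ vanish on other tuples. Form $\Psi$ with the kernel
$\kappa_1+\kappa_2$, whose mass is at most $CR^3$. If a ball of $Y$
has no bond to an inner ball, all its bonded neighbors lie in $Y$, and
we give it the parents used in the main estimate. If it has a bond to
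an inner ball, we give it the triple $\vy$ of its block. There are
$O(R^2)$ balls of this second kind in a block, and each satisfies
\[
\delta^{-k(\vx,\vn)}\le\delta^{-3}\le(1+\|u\|)^4\,\kappa_2(\vy;\vx).
\]
Parents are always lower than their child, so there are no cycles.

We now distribute the factors of $e^{tN}W_r(V)$.
\begin{enumerate}
\item By Lemma~\ref{lemma:sweep},
  $\delta^{-m/2}\le\prod_\vv\delta^{-k(\vv,\vn)}$. A free ball
  contributes $1$, and an inner ball at most $\delta^{-3}$. The
  contributions of $Y$, times the factors $w_r$ of the bonds within
  $Y$, are at most $\Psi(Y)\prod_{\text{solid}}(1+\|u\|)^{CR^2}$.
\item We keep $w_r$ on the edges of each $B$, and bound it by $1$ on
  the remaining bonds.
\item The powers of $z$, $\chi$, and $e^t$ give $z$ for each ball in a
  fluid block, $z\chi^6e^t$ for each inner ball, and at most $C$ for
  each ball of $Y$.
\item We keep the factor $e^{-s}$ on pairs inside a fluid block and on
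  the edges of each $B$, and discard it elsewhere.
\item The solvent factor is at most
  $e^{o(|\Lambda|)}\prod Z_S(Q^+|\,V\cap Q^+)$. The spoiled blocks
  contribute $e^{O_R(I)}$. A solid block contributes at most
  \[
  e^{CR^2}Z_S(Q\,|\,B)\le e^{CR^2+\rho R^3\sigma(R)}/J(B).
  \]
\end{enumerate}
Using \eqref{eqn:Y} and \eqref{eqn:loss}, we find that for large
$\Lambda$, the weight $e^{tN}W_r(V)$ is at most
\begin{equation}\label{eqn:factor}
e^{C|\Lambda|\log R/R}\ \Psi(Y)
\prod_{\text{fluid}}W_0(V\cap Q^+)
\prod_{\text{solid}}
\frac{e^{\rho R^3(\lambda(R)+t)}\prod_e w_r(g_e)}
{J(B)\,\delta^{3|B|}\,(1+\|u\|)^7}.
\end{equation}
Here $W_0$ is taken in the cube $Q^+$, and $u$ is now restricted to
$B$.

It remains to integrate \eqref{eqn:factor} over all the data. Fix $Y$
and the kind of each block. A fluid block gives at most
$\exp((R+110)^3p_0)$, by \eqref{eqn:super}. In a solid block there are
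$O(R^3)$ choices of $\vy$, and by Lemma~\ref{lemma:few} at most
$e^{CR^2}$ choices of $B$. The substitution \eqref{eqn:chart} cancels
$\delta^{3|B|}$. By \eqref{eqn:u}, it leaves
\[
\int_{\|u\|\le L^2}(1+\|u\|)^{-7}\prod_e w_r(g_e)\,du.
\]
On this domain $g_e-\ell_e(u)\to0$ uniformly as $r\to0$. The integrand
is at most $C_R(1+\|u\|)^{-7}\prod e^{-|\ell_e|/2}$, which is
integrable by Lemma~\ref{lemma:rigid}. By dominated convergence the
integral tends to $J(B)$. So a solid block gives at most $\exp(\rho
R^3(\lambda(R)+t)+CR^2)$.

Finally, Lemma~\ref{lemma:count} with $M=CR^3$ bounds the integral of
$\Psi(Y)$ over the sets satisfying \eqref{eqn:Y} by
$e^{C|\Lambda|\log R/R}$. The kinds of the blocks can be chosen in at
most $3^{|\Lambda|/R^3}$ ways. Since $p_0\ge0$, the left side of
\eqref{eqn:upper} is at most
\[
\max\{p_0,\rho(\lambda(R)+t)\}+C\log R/R.
\]
Let $R\to\infty$ along a sequence on which $\lambda(R)\to\lambda$.
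\qed\end{proof}

\section{Depletion}\label{sec:depletion}

This section integrates out the balls of radius $r$. We use the Mayer
expansion with the tree bound, in the following
form~\cite[Ch.~4]{Ruelle}, \cite{Penrose}. If $22\eta<1$, there are
signed measures $\omega_n$ on $n$-tuples of points, invariant under
permutations and isometries, with these properties.
\begin{enumerate}
\item $\omega_1$ is $\zeta$ times Lebesgue measure, and $\omega_n$ is
  supported on tuples of diameter at most $2r(n-1)$.
\item The tuples with first point in a set $E$ have $|\omega_n|$-mass
  at most $e\zeta(22\eta)^{n-1}|E|$.
\item Set $\omega=\sum_{n\ge1}\omega_n$. For bounded measurable $A$,
  the partition function of the small balls centered in $A$ has
  logarithm $\omega\{\text{tuples contained in }A\}$.
\end{enumerate}
We take $\eta\le\eta_0$, where $22\eta_0\le e^{-3}$.

The \newterm{zone} of a ball is the concentric ball whose radius is
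larger by $r$. For a finite family $\mathcal B$ of balls, let $E$ be
the union of their zones. The small balls in $A$ leave room for
$\mathcal B$ with probability
\begin{equation}\label{eqn:room}
\exp\bigl(-\omega\{\text{tuples contained in $A$ that meet $E$}\}\bigr).
\end{equation}
The limit as $A$ exhausts space is denoted $\Xi(\mathcal B)$.

\begin{lemma}[pair attraction]\label{lemma:pair}
Fix a finite set of radii. For small $r$, and nonoverlapping balls
$\mathcal B$ with radii $q_i$ in this set and gaps $h_{ij}$,
\[
\log\Xi(\mathcal B)=\sum_i\log\Xi(q_i)+\sum_{i<j}\phi_{q_iq_j}(h_{ij})
+O(e^{-c/r})\,|\mathcal B|,
\]
where
\[
\phi_{qq'}(h)=\frac{2qq'}{q+q'}\,\beta\,(1-h/2r)_+^2
+O\bigl(\beta(\eta+r)e^{-h/r}\bigr).
\]
The function $\phi_{qq'}$ has Lipschitz constant $O(r^{-3})$. The same
expansion holds for \eqref{eqn:room} if the balls stay a fixed
positive distance from the complement of $A$.
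\end{lemma}

\begin{proof}
Let $\phi_{qq'}(h)$ be the $\omega$-measure of the tuples that meet
both zones of a pair. If a tuple meets $k\le2$ zones, then
$-1_{k\ge1}=-k+\binom k2$. So the error in the expansion comes from
tuples that meet at least three zones. No point lies in three of the
closed balls, and by compactness such a tuple has diameter at least
$c$. Hence it has $n\ge c/r$ points. The same is true of a tuple that
meets a zone and leaves $A$. An $n$-tuple meets $O(n^3)$ zones. The
error per ball is therefore at most
\[
C\zeta\sum_{n\ge c/r}n^7(22\eta)^{n-1}=O(e^{-c/r}).
\]

The term $n=1$ of $\phi_{qq'}$ is $\zeta$ times the volume of a lens,
namely
\[
\zeta\,\frac{\pi qq'}{q+q'}\,(2r-h)_+^2\,(1+O(r)),
\]
and $\beta=2\pi\zeta r^2$. An $n$-tuple can meet both zones only if
$h\le2nr$, and its first point then lies in a lens of volume
$O(n^3r^2)$. Summing over $n\ge\max(2,h/2r)$ gives $O(\beta\eta
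e^{-h/r})$. Finally, moving a ball a distance $x$ changes its zone by
a set of volume $O(x)$. The tuples meeting that set have mass
$O(\zeta x)=O(r^{-3}x)$.
\qed\end{proof}

\begin{lemma}[adding a species]\label{lemma:add}
Fix $\tau$ and a solvent $S$ with $k$ species. Form $S'$ by adding
balls of radius $r$, with $\eta$ given by \eqref{eqn:eta}, and
dividing the activity of species $j\le k$ by $\Xi(r_j)$. Let $Z^\circ$
be the partition function of the new species alone in $\Lambda_{k+1}$.
As $r\to0$, uniformly in $\Lambda$ and in packings $V\subset\Lambda$,
\[
\frac{Z_{S'}(\Lambda^+|\,V)}{\Xi(1)^{|V|}\,Z^\circ}
=Z_S(\Lambda^+|\,V)\,f_r(V)\,e^{o(1)|\Lambda|}.
\]
\end{lemma}

\begin{proof}
Integrate out the new species by Lemma~\ref{lemma:pair}. There are
$O(|\Lambda|)$ older balls, all at a fixed positive distance from the
complement of $\Lambda_{k+1}$, and $\beta(\eta+r)\to0$. The factors
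$\Xi$ cancel. We obtain the right side multiplied by $\EE e^F$. Here
$\EE$ refers to the solvent $S$ in the presence of $V$, and $F\ge0$ is
the sum of the main terms of $\phi$ over the bonds that involve a
solvent ball.

\claim{We claim that $\EE e^F\le e^{o(1)|\Lambda|}$.} Each such bond
contributes at most $\beta/128$. A solvent ball is bonded to at most
twelve balls that are at least as large, as one sees by shrinking them
toward it until they have its size. Hence $e^F\le r^{-|X|/5}$, where
$X$ is the set of solvent balls that have a bond. Sum this bound over
all sets $X$ of solvent balls in which each ball is bonded to another
ball of $X\cup V$. Correlation functions of hard balls are at most the
products of their activities, so we may integrate over $X$ freely.
Split $X$ into connected components under bonds. A single ball must be
bonded to $V$. A component of $n\ge2$ balls has one of $n^{n-2}$
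spanning trees, and each edge confines a ball to a shell of volume
$O(r)$. Therefore
\[
\log\EE e^F\le Cr^{4/5}|V|+C|\Lambda|\sum_{n\ge2}\frac{n^{n-2}}{n!}
(Cr^{-1/5})^n\,r^{n-1}=O(r^{3/5})\,|\Lambda|.
\]
\qed\end{proof}

We also need boundary conditions for two sizes. In a Gibbs measure,
condition on all the balls centered outside a cube $\Lambda$. The
region $A$ left to the small centers contains all points of $\Lambda$
at distance more than $2$ from its boundary. The tuples that meet $E$
and leave $A$ then have total mass $O_r(|\Lambda|^{2/3})$. By
Lemma~\ref{lemma:pair}, the unit balls in $\Lambda$ have a density
proportional to a function $\tilde W$ with
\begin{equation}\label{eqn:bc}
\log\tilde W(V)\le|V|\log z+\sum_{\text{pairs}}\phi_{11}(h)
+O(e^{-c/r})|\Lambda|+O_r(|\Lambda|^{2/3}).
\end{equation}
Equality holds, with errors of the same form, when $V$ stays at
distance $2$ from the boundary. The errors are uniform in the
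conditioning.

\section{Freezing}

\begin{proof}[of Theorem~\ref{thm:two}]
Take $S$ empty, $s=0$, and $\sigma=\sigma_S$. Then $p_0=p(z)$, and
$\Pi_r=p_r+o(1)$ by Lemma~\ref{lemma:add}. Theorem~\ref{thm:limit}
gives the limit of $\Pi_r$.

Let $\EE$ refer to a translation-invariant Gibbs measure of the
mixture, and count $N$ and $I$ in the packing $V\cap\Lambda$. In the
estimates that follow, $\Lambda$ grows first and then $r\to0$. By
\eqref{eqn:bc}, Theorem~\ref{thm:limit}, and Jensen's inequality,
\begin{equation}\label{eqn:tilt}
t\,\EE N/|\Lambda|\le\max\{p(z),\rho(\lambda+t)\}-\max\{p(z),\rho\lambda\}+o(1).
\end{equation}
In the same way, the main estimate gives $\EE I/|\Lambda|\le C/L$.

Suppose that $\rho\lambda>p(z)$. A small negative $t$ in
\eqref{eqn:tilt} gives $\EE N/|\Lambda|\ge\rho-o(1)$. So the full
balls have intensity at least $\rho-o(1)$, and $\nu$ has
$\iota_b\ge6\rho$ for every $b>0$. Its intensity is $\rho$ by
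Lemma~\ref{lemma:hales}. By Lemma~\ref{lemma:recognize}, it is almost
surely layered.

Suppose that $p(z)>\rho\lambda$. A small positive $t$ shows that the
intensity of bonded unit balls tends to zero. Fix a cube $Q$, and
condition on the unit balls outside it. Condition also on the small
balls outside a much larger cube, apply \eqref{eqn:room}, and let that
cube grow. This shows that the unit balls $V$ in $Q$ have conditional
weight $\tilde z^{|V|}e^{-\omega(\mathcal T)}$, where $\mathcal T$ is
the set of tuples that meet a zone of $V$ and no zone of an outside
unit ball. If no ball of $V$ has a bond, the proof of
Lemma~\ref{lemma:pair} shows that this weight is $z^{|V|}(1+o(1))$.

The event that no ball in $Q$ has a bond has probability $1-o(1)$. It
also has probability $1-O(r)$ for unit balls alone at activity $z$,
under every boundary condition. Thus resampling the balls in $Q$ by
the rule for unit balls alone changes their law by $o(1)$ in total
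variation. This rule is weakly continuous at every boundary condition
with no center on $\partial Q$, hence $\nu$-almost everywhere. So it
preserves $\nu$, and $\nu$ is a Gibbs measure.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:demix}]
Now $\beta/\log(1/r)\to\infty$. If $\eta_0$ is small,
Lemma~\ref{lemma:pair} shows that $\phi_{11}$ attains a maximum
$\beta^*\ge\beta/2$ at some gap $h^*\le2r$. Set $y=\log z+6\beta^*$,
and fix a small $b>0$. Gaps larger than $b$ contribute
$o(1)|\Lambda|$ to \eqref{eqn:bc}. So, with the same order of limits
as before,
\[
\log\tilde W(V)\le y|V|-\beta^*\bigl(6|V|-m_b(V)\bigr)+o(1)|\Lambda|.
\]
Let $Z=\int\tilde W\,dV$. The entropy of the density $\tilde W/Z$ is
at most $\log\int dV\le|\Lambda|$. Averaging over the boundary
condition gives
\[
\EE\log Z/|\Lambda|\le y\iota-\beta^*(6\iota-\iota_b)+2.
\]

For a lower bound, take an FCC lattice with nearest distance
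$2+h^*+2r^4$, and move each ball by at most $r^4$. Neighboring pairs
have $\phi_{11}\ge\beta^*-1$, by the Lipschitz bound. The lattice has
$\rho'=\rho-O(r)\ge\iota$ points per unit volume. Using either these
packings or the empty packing, we get
\[
\log Z/|\Lambda|\ge\max\{0,\ \rho'(y-C\log\tfrac1r)\}-1
\ge\iota\,(y-C\log\tfrac1r)-1,
\]
where $C$ does not depend on $z$. It follows that $6\iota-\iota_b\le
C\log(1/r)/\beta^*\to0$. Lemma~\ref{lemma:recognize} applies to every
limit law.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:many}]
Assume that $\varepsilon<\rho$. Species $K$ will have its volume
fraction given by \eqref{eqn:eta}, with parameters $r_K$ and $\tau_K$.
After $K$ steps, let $z^{|V|}\Omega_K(V)$ be the weight of the packing
$V$, with the solvent integrated out and divided by the constants
$Z^\circ$ of these steps. Thus $\Omega_0=1$. By Lemma~\ref{lemma:add},
if $r_K$ is small enough then
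\begin{equation}\label{eqn:step}
\bigl|\log\Omega_K-\log(\Omega_{K-1}f_{r_K})\bigr|\le2^{-K}|\Lambda|.
\end{equation}
We impose this, and we also require the nominal volume fraction of
species $K$ to be less than $2^{-K}\varepsilon$.

Let $P_K(y;s,b)$ be the pressure of $e^{y|V|-s\,m_b(V)}\Omega_K(V)$.
Set $y_0=\log(\varepsilon/3)$ and
\[
F_K(y;s,b)=P_K(y;s,b)-\rho\,(y-y_0)-p(e^{y_0}).
\]
We omit $s$ and $b$ when $s=0$. The function $F_K$ is convex in $y$.
By the density bound in Lemma~\ref{lemma:hales}, it is nonincreasing.
Apply Lemma~\ref{lemma:add} and Theorem~\ref{thm:limit} to the solvent
present after $K$ steps. They show that $\tau_{K+1}$ can be chosen so
that, for all $y,s,b$,
\begin{equation}\label{eqn:rec}
F_{K+1}(y;s,b)\longrightarrow
\max\Bigl\{F_K(y;s,b),\ -\frac1{K+1}-6\rho s\Bigr\}
\quad\text{as }r_{K+1}\to0.
\end{equation}

Set $b_j=1/(10j)$. \claim{We claim that the radii, together with
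numbers $y_K<y_K'$ and $s_K>0$, can be chosen with the following
properties.}
\begin{enumerate}
\item $F_K(y_K)=0$ and $F_K(y_K')<-(\rho-\varepsilon)(y_K'-y_K)$.
\item $y_K'-y_K\le2^{-K}$ and $|y_K-y_{K-1}|\le2^{-K}$.
\item $F_K(K)\ge-2/K$.
\item $F_K(y_j';s_j,b_j)<-6\rho s_j$ for $1\le j\le K$.
\end{enumerate}
For $K=0$ only the first property is required. It holds with
$y_0'=y_0+1$, because the density of hard balls is at most their
activity. Given step $K$, choose $y_{K+1}'\in(y_K,y_K')$ with
\[
y_{K+1}'-y_K<2^{-K-1},\qquad F_K(y_{K+1}')>-1/(K+1).
\]
By convexity, the inequality in the first property remains true with
$y_{K+1}'$ in place of $y_K'$. By \eqref{eqn:rec}, $F_{K+1}\to F_K$ on
$(-\infty,y_{K+1}']$. Since $F_K$ changes sign at $y_K$, the function
$F_{K+1}$ has a zero $y_{K+1}$ that tends to $y_K$. So the first two
properties hold for small $r_{K+1}$. By \eqref{eqn:rec}, so do the
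third and, for $j\le K$, the fourth. Fix such a radius. For $j=K+1$,
choose $s_j$ with $0<6\rho s_j<-F_j(y_j')$, and use
$F_j(y;s,b)\le F_j(y)$. This proves the claim.

Let $y_c=\lim y_K=\lim y_K'$ and $z_c=e^{y_c}$. By \eqref{eqn:step},
$P_{K+1}\ge P_K-2^{-K-1}$. Hence $P=\lim P_K$ and $F=\lim F_K$ exist,
and $P_K\le P+2^{-K}$. The first and third properties give $F(y)=0$
for $y>y_c$. Since $P$ is increasing in $y$, it is finite everywhere.
By the first property and convexity, the slopes of $P$ on
$(-\infty,y_c)$ are at most $\varepsilon$. By the fourth,
\begin{equation}\label{eqn:penalty}
P(y;s_j,b_j)\le P(y)-6\rho s_j\qquad\text{for }y>\max(y_c,y_j').
\end{equation}

\claim{We claim that the limit $K\to\infty$ exists in each cube and
has pressure $P$.} If no two balls of $V$ touch, then $f_{r_K}(V)=1$
for large $K$. So by \eqref{eqn:step}, $\Omega_K(V)$ converges to a
limit $\Omega_\infty(V)$. For $k<K\le\infty$, set
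\[
\Omega_{k,K}=\Omega_k\prod_{k<i\le K}f_{r_i}.
\]
This increases with $K$, and it differs from $\Omega_K$ by a factor of
at most $\exp(2^{-k}|\Lambda|)$. For finite $K$, its pressure is at
most $P+2^{1-k}$. Its normalizing constants $Z^\circ$ depend only on
the first $k$ steps. Hence \eqref{eqn:super} gives, uniformly in
finite $K$,
\[
\log\int e^{y|V|-s\,m_b}\,\Omega_{k,K}\,dV
\le\bigl(P(y;s,b)+2^{1-k}\bigr)|\Lambda|+o(|\Lambda|),
\]
with a right side that is finite for each cube. By monotone
convergence the bound holds for $K=\infty$. Dominated convergence now
shows that $\mu^K_{\Lambda,z}$ converges in total variation to the law
$\mu_{\Lambda,z}$ with density proportional to
$z^{|V|}\Omega_\infty$. Touching pairs have probability zero under any
density. Letting $k\to\infty$ shows that $\Omega_\infty$ has pressure
at most $P(y;s,b)$. The reverse inequality follows from
$\Omega_\infty\ge\Omega_k\exp(-2^{-k}|\Lambda|)$. This proves the
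claim.

Every limit $\nu$ in the theorem is translation invariant. If $z<z_c$,
then by convexity its intensity is at most the right derivative of $P$
at $\log z$, and so at most $\varepsilon$. If $z>z_c$, then
\eqref{eqn:penalty} and Jensen's inequality show that the mean of
$m_{b_j}$ under $\mu_{\Lambda,z}$ is at least $(6\rho-o(1))|\Lambda|$,
for every large $j$. Thus $\nu$ has $\iota_{b_j}\ge6\rho$. Its
intensity is at least $\iota_{b_j}/6$ and at most $\rho$, hence equal
to $\rho$. By Lemma~\ref{lemma:recognize}, $\nu$-almost every packing
is layered.
\qed\end{proof}

\raggedright
\end{document}
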